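\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\tcov}{t_{\mathrm{cov}}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\newcommand{\taucov}{\tau_{\mathrm{cov}}}
\newcommand{\reff}{R_{\mathrm{eff}}}

\title{A sharp majorizing measure theorem for Gaussian free fields and cover times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We evaluate the expected maximum of the Gaussian free field on an arbitrary finite graph, with the exact constant and an additive error of the order of the square root of the resistance diameter. The answer is an explicit convex program in the hitting times. It follows that the square root of the cover time of every graph equals the value of this program, up to a universal multiple of the square root of the maximal hitting time. On a vertex-transitive graph the answer depends only on the spectrum and has a closed form.
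\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite connected graph on $n\ge2$ vertices, and run the random walk on $G$ in continuous time with jump rate one. Write $\taucov$ for the time needed to visit every vertex, and $\tcov=\max_v\E_v\taucov$ for the \emph{cover time}. Let $H(u,v)$ be the expected time to reach $v$ from $u$, and let $\thit=\max_{u,v}H(u,v)$. These expectations are the same in discrete time. A \emph{Gaussian free field} (GFF) on $G$ is a centered Gaussian process $\{\eta_v\}$ for which $\E(\eta_u-\eta_v)^2$ is the effective resistance $\reff(u,v)$. We allow conductances $c_{uv}$ and self-loops, in which case $|E|$ stands for $\frac12\sum_{u,v}c_{uv}$.

Ding \cite{Ding}, for trees and bounded-degree graphs, and Zhai \cite{Zhai}, for all graphs, proved that
\[
\tcov=(1+o(1))\,|E|\,\bigl(\E\max_v\eta_v\bigr)^2\qquad\text{whenever }\thit=o(\tcov).
\]
This exchanges one extreme value problem for another. The theory of majorizing measures evaluates the second problem only up to a universal factor, and the exact constant has been found one family of graphs at a time. In this paper we find it for all graphs. Define
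\begin{equation}\label{eq-Gamma}
\Gamma(G)=\frac12\,\inf_\mu\,\max_{v\in V}\int_0^\infty
\log\frac{1}{\sum_{u}\mu(u)\,e^{-H(u,v)/s^2}}\;ds,
\end{equation}
where $\mu$ ranges over the probability measures on $V$. Throughout, $C$ and $c$ are positive universal constants that may change from line to line.

\begin{theorem}\label{thm-gff}
For every finite connected graph $G$, with arbitrary conductances,
\[
\Bigl|\sqrt{|E|}\;\E\max_v\eta_v-\Gamma(G)\Bigr|\le C\sqrt{\thit}.
\]
\end{theorem}

\begin{theorem}\label{thm-cover}
In the same setting, $|\sqrt{\tcov}-\Gamma(G)|\le C\sqrt{\thit}$. Moreover, for every starting vertex and every $\lambda\ge0$,
\[
\P\Bigl(\bigl|\sqrt{\taucov}-\Gamma(G)\bigr|\ge\lambda\sqrt{\thit}\Bigr)\le Ce^{-c\lambda^2}.
\]
In particular, $\tcov=(1+o(1))\,\Gamma(G)^2$ along any sequence of graphs with $\thit=o(\tcov)$.
\end{theorem}

\begin{remark}
The function minimized in (\ref{eq-Gamma}) is convex in $\mu$. The uniform measure gives $\Gamma(G)^2\le\thit\log n$, which is the bound of Matthews \cite{Matthews} with its sharp constant.
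\end{remark}

On graphs with enough symmetry there is nothing left to optimize.

\begin{theorem}\label{thm-spectral}
Let $G$ be vertex-transitive, with transition matrix $P$, and let $0=\gamma_1<\gamma_2\le\dots\le\gamma_n$ be the eigenvalues of $I-P$. Let $\Theta$ be the least concave function on $[0,\log n]$ such that $\Theta(\log j)\ge\sum_{2\le i\le j}1/\gamma_i$ for $1\le j\le n$. Then
\[
\Bigl|\sqrt{\tcov}-\int_0^{\log n}\sqrt{\Theta'(x)}\,dx\Bigr|\le C\sqrt{\thit}.
\]
The same holds with $\sqrt{|E|}\,\E\max_v\eta_v$ in place of $\sqrt{\tcov}$.
\end{theorem}

\begin{remark}
On the torus $\mathbb Z_N^2$, counting lattice points gives $\sum_{2\le i\le j}1/\gamma_i=\frac n\pi\log j+O(n)$, and $\thit=O(n\log n)$. Hence $\tcov\sim\frac4\pi N^2\log^2N$, which is the theorem of Dembo, Peres, Rosen and Zeitouni \cite{DPRZ}.

For an example where $\Theta$ is not linear, take the Cartesian product of $\mathbb Z_N^2$ with the complete graph $K_m$, and let $N,m\to\infty$. The lowest $N^2$ eigenvalues are those of the torus multiplied by $4/(m+3)$, and the others are $1+o(1)$. To first order, $\Theta$ has slope $n/(4\pi)$ up to $2\log N$ and slope $n/\log m$ afterwards. Therefore
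\[
\tcov\sim n\Bigl(\frac{\log N}{\sqrt\pi}+\sqrt{\log m}\Bigr)^2 .
\]
\end{remark}

The passage from the field to the walk is provided by the following result, which is valid for arbitrary conductances.

\begin{theorem}[{\cite[Theorem 1.1]{Zhai}}]\label{thm-Zhai}
Let $R=\max_{u,v}\reff(u,v)$. For every starting vertex and all $\lambda\ge C$,
\[
\P\Bigl(\bigl|\taucov-|E|(\E\max_v\eta_v)^2\bigr|\ge|E|\bigl(\sqrt{\lambda R}\;\E\max_v\eta_v+\lambda R\bigr)\Bigr)\le Ce^{-c\lambda}.
\]
\end{theorem}

The commute time identity gives $|E|R\le\thit$. Outside the event in Theorem \ref{thm-Zhai}, the quantities $\sqrt{\taucov}$ and $\sqrt{|E|}\,\E\max_v\eta_v$ therefore differ by at most $2\sqrt{\lambda\thit}$. Integrating this tail bound and using the triangle inequality in $L^2$, we get
\begin{equation}\label{eq-cov-gff}
\Bigl|\sqrt{\tcov}-\sqrt{|E|}\;\E\max_v\eta_v\Bigr|\le C\sqrt{\thit}.
\end{equation}
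So both parts of Theorem \ref{thm-cover} follow from Theorem \ref{thm-gff}.

We next explain the idea behind Theorem \ref{thm-gff}. Chaining describes the location of the maximum by nested partitions, and a constant factor is lost in constructing them. We use a random walk in their place. Change the speed of the walk so that its stationary measure is the law of the maximizer, and start it at the maximizer. Its positions at shorter and shorter times are finer and finer descriptions of the starting point. The Markov property makes these descriptions nested at no cost, and the diagonal of the heat kernel controls both their accuracy and the information they carry. This gives an upper bound.

The same heat kernel splits the field into independent layers. Since it is a probability density, each vertex is noticeably correlated with very few others in a fine layer. A second moment argument then gives a matching lower bound. Finally, the maximum principle translates heat kernels into hitting times.

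\subsection{Related work}

Ding, Lee and Peres \cite{DLP} showed that $\tcov$ and $|E|(\E\max_v\eta_v)^2$ agree up to a universal factor, improving on \cite{Matthews,KKLV}. Together with Talagrand's theorem \cite{Talagrand}, this expresses the order of the cover time through the commute time metric. Ding \cite{Ding} reduced the sharp comparison to a stochastic domination, which was proved by Lupu \cite{Lupu} and Zhai \cite{Zhai}. Meka \cite{Meka} gave an algorithm that approximates any Gaussian supremum to a fixed relative accuracy, but it provides no formula.

Exact constants were obtained for regular trees in \cite{Aldous}, and for the planar lattice in \cite{BDG,DPRZ}. In the planar case even limit laws for the cover time are now available \cite{LS,Zhou,DRZ}; these are much finer than our error term. For vertex-transitive graphs, Hermon \cite{Hermon} characterized the concentration of the cover time through the spectral gap.

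Several ingredients of our proof come from elsewhere. The integral in Theorem \ref{thm-spectral} has the form of the ground state energy of Derrida's continuous random energy model; see Bovier and Kurkova \cite{BK}. Chaining with mutual information is due to Asadi, Abbe and Verd\'u \cite{AAV}. Liu \cite{Liu} described general Gaussian suprema by a rate-distortion integral, and van Handel \cite{vH} used interpolation functionals similar to (\ref{eq-K}) below, in both cases up to constant factors. The nesting of descriptions is called successive refinement in information theory \cite{EC}. Decomposing a covariance into nonnegative kernels goes back to Kahane \cite{Kahane}, and tubes of width $x^{1/3}$ are familiar from inhomogeneous branching Brownian motion \cite{FZ12}. Our contribution is to show that, after a time change, the heat flow on any graph supplies the hierarchy that these methods need, with no loss in the constant.

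\subsection{Preliminaries}\label{sec-prelim}

\emph{Normalization.} Let $\pi$ be the stationary distribution and $\cE(f,h)=\int f\,(I-P)h\,d\pi$. Let $\mathcal H$ be the space of functions on $V$ modulo constants, with inner product $\langle f,h\rangle=\cE(f,h)$ and norm $|\cdot|$. Put
\[
g(u,v)=\sum_w\pi(w)H(w,v)-H(u,v),\qquad a_v=g(\cdot,v).
\]
Since $(I-P)a_v=\mathbf 1_v/\pi(v)-1$ and $\int a_v\,d\pi=0$, we have
\begin{equation}\label{eq-green}
\langle a_v,f\rangle=f(v)-\int f\,d\pi,\qquad
\langle a_u,a_v\rangle=g(u,v),\qquad H(u,v)=g(v,v)-g(u,v).
\end{equation}
Thus $|a_u-a_v|^2=H(u,v)+H(v,u)=2|E|\reff(u,v)$. If $Z$ is a standard Gaussian vector in $\mathcal H$, then
\[
M:=\E\max_v\langle a_v,Z\rangle=\sqrt{2|E|}\;\E\max_v\eta_v .
\]
Now speed up the walk by the factor $\thit$. This multiplies $\cE$ by $\thit$, divides $H$ and $g$ by $\thit$, divides $M$ and $\Gamma$ by $\sqrt{\thit}$, and preserves (\ref{eq-green}). \emph{From here until the end of Section \ref{sec-compare} we assume that $\thit=1$.} Then $|g(u,v)|\le1$ and $|a_u-a_v|^2\le2$. Write
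\[
\psi_v^\mu(\beta)=-\log\sum_u\mu(u)e^{-\beta H(u,v)},\qquad
J(\psi)=\int_0^\infty\psi(\lambda^2/2)\,\frac{d\lambda}{\lambda^2}.
\]
After the substitution $s=\sqrt2/\lambda$, Theorem \ref{thm-gff} reads
\begin{equation}\label{eq-goal}
\Bigl|M-\inf_\mu\max_vJ(\psi_v^\mu)\Bigr|\le C.
\end{equation}

\emph{Time changes.} For a probability measure $\alpha$ on $V$, let $a_\alpha=\int a_v\,\alpha(dv)$. Let $\nu$ be a probability measure with full support. The \emph{$\nu$-walk} $(X_t)$ is the reversible chain with stationary measure $\nu$ and Dirichlet form $\cE$. Let $P_t$ be its semigroup and $p_t(u,v)$ its transition density with respect to $\nu$. Then
\[
p_t(u,v)=\sum_{i=1}^ne^{-\gamma_it}\varphi_i(u)\varphi_i(v),
\]
where the $\varphi_i$ are orthonormal in $L^2(\nu)$, $\varphi_1=1$, and $0=\gamma_1<\gamma_2\le\dots\le\gamma_n$ now denote the eigenvalues of the $\nu$-walk. The vectors $\varphi_i/\sqrt{\gamma_i}$, $i\ge2$, form an orthonormal basis of $\mathcal H$. By (\ref{eq-green}),
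\begin{equation}\label{eq-expansion}
a_v-a_\nu=\sum_{i\ge2}\frac{\varphi_i(v)}{\gamma_i}\,\varphi_i,\qquad
\langle a_u-a_\nu,a_v-a_\nu\rangle=\int_0^\infty\bigl(p_t(u,v)-1\bigr)\,dt .
\end{equation}
We have $|a_v-a_\nu|^2\le2$ and $\int|a_v-a_\nu|^2\,\nu(dv)\le\max_v|a_v|^2\le1$. Also, $p_t(v,v)$ decreases in $t$ and $p_t(u,v)^2\le p_t(u,u)p_t(v,v)$. Hence
\begin{equation}\label{eq-basic}
\sum_{i\ge2}\frac1{\gamma_i}\le1,\qquad\int_0^1p_t(v,v)\,dt\le3,\qquad p_t(u,v)\le\frac3t\quad\text{for }t\le1.
\end{equation}
For integers $x\ge0$ and real $\beta\ge0$, define
\begin{equation}\label{eq-K}
r_v(x)=\int_0^{e^{-x}}p_t(v,v)\,dt,\qquad K_v^\nu(\beta)=\min_{x\in\{0,1,2,\dots\}}\bigl(x+\beta r_v(x)\bigr).
\end{equation}
The sequence $r_v$ is strictly decreasing, and $e^{-x}\le r_v(x)\le e^{-x}/\nu(v)$. The function $K_v^\nu$ is concave, vanishes at $0$, has slopes in $[0,3]$, and grows logarithmically. Our intermediate quantity is
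\[
\Phi(\nu)=\int J(K_v^\nu)\,\nu(dv).
\]

\emph{Gaussian estimates.} We use the Sudakov--Fernique inequality, and the fact that the variance of the maximum of a Gaussian vector is at most the largest variance of a coordinate; see, for example, \cite{BLM}. A probability measure with mean $z$ has relative entropy at least $|z|^2/2$ with respect to the standard Gaussian measure. So for every random variable $T$ with finitely many values,
\begin{equation}\label{eq-info}
\E\bigl|\E(Z\mid T)\bigr|^2\le2I(Z;T),
\end{equation}
where $I$ is mutual information. Finally, by the small ball estimate for Brownian motion $(\mathsf B_t)$, there is a universal constant $A\ge1$ such that
\begin{equation}\label{eq-smallball}
\P\Bigl(\sup_{t\le4\omega^3}|\mathsf B_t|\le\omega\Bigr)\ge e^{-A\omega}\qquad\text{for all }\omega\ge1.
\end{equation}

\subsection{Outline of the paper}

Section \ref{sec-upper} shows that $M\le\Phi(\nu)+C$ when $\nu$ is the law of the maximizer. Section \ref{sec-lower} shows that $M\ge\Phi(\nu)-C$ for every $\nu$. In Section \ref{sec-compare} we compare $\Phi$ with (\ref{eq-Gamma}) and deduce Theorems \ref{thm-gff} and \ref{thm-spectral}. Section \ref{sec-discussion} discusses what lies beyond the error term. It includes a deterministic quasi-polynomial algorithm that computes the cover time to any inverse polynomial accuracy.

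\section{Locating the maximum by heat flow}\label{sec-upper}

Let $v^*$ be the vertex that maximizes $\langle a_v,Z\rangle$. By (\ref{eq-green}) it is the maximizer of the function $Z$, which has a positive density on $\mathcal H$. So $v^*$ is almost surely unique and its law has full support. In this section we prove the following upper bound.

\begin{prop}\label{prop-upper}
If $\nu$ is the law of $v^*$, then $M\le\Phi(\nu)+C$.
\end{prop}

For $m\ge1$, set
\[
\lambda_m=m^2,\qquad\beta_m=\frac{\lambda_m\lambda_{m+1}}2,\qquad w_m=\frac1{\lambda_m}-\frac1{\lambda_{m+1}}\le\frac2{m^3}.
\]
The next lemma constructs nested descriptions of $v^*$. The $m$th one trades information against squared error at the rate $\beta_m$.

\begin{lemma}\label{lem-code}
There are random variables $T_1,T_2,\dots$, each with finitely many values and each a function of the next, such that $D_m=\E|a_{v^*}-\E(a_{v^*}\mid T_m)|^2$ satisfies
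\[
I(Z;T_m)+\beta_mD_m\le\int K_v^\nu(\beta_m)\,\nu(dv)+Cm\log(m+1).
\]
\end{lemma}

\begin{proof}
Let $x_m(v)$ be a minimizer in the definition of $K_v^\nu(\beta_m)$, so that $x_m(v)\le3\beta_m$. Adding the optimality inequalities for $m$ and $m+1$ gives $r_v(x_{m+1}(v))\le r_v(x_m(v))$. Hence $x_m(v)$ is nondecreasing in $m$.

Given $Z$, run the $\nu$-walk $X$ from $v^*$. Put $t_m=\beta_m^{-2}e^{-x_m(v^*)}$, which decreases in $m$, and let
\[
T_m=\bigl(x_1(v^*),\dots,x_m(v^*),\,X_{t_1},\dots,X_{t_m}\bigr).
\]

We first bound the information. Let $T_m'=(x_1(v^*),\dots,x_m(v^*),X_{t_m})$. By the Markov property at time $t_m$, the variables $T_m$ and $v^*$ are independent given $T_m'$. Therefore $I(Z;T_m)\le I(v^*;T_m)=I(v^*;T_m')$. The last quantity is at most the average relative entropy of the conditional law of $T_m'$ given $v^*$, with respect to any fixed probability measure. We take the product of $\nu$ with the uniform measure on the integer sequences in $\prod_{i\le m}[0,3\beta_i]$. By (\ref{eq-basic}),
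\begin{equation}\label{eq-rate}
I(Z;T_m)\le\sum_{i\le m}\log(1+3\beta_i)+\E\log p_{t_m}(v^*,X_{t_m})\le\E\,x_m(v^*)+Cm\log(m+1).
\end{equation}

We next bound the error. Fix an integer $0\le x\le3\beta_m$, and let $t=\beta_m^{-2}e^{-x}$ and $\tau=e^{-x}/2$. Since $\beta_m\ge2$, we have $t\le\tau$. Apply the semigroup to the $\mathcal H$-valued function $a\colon v\mapsto a_v$. For every $v$,
\begin{equation}\label{eq-bias-var}
\E_v\bigl|a_v-(P_\tau a)(X_t)\bigr|^2=\bigl|a_v-(P_{\tau+t}a)(v)\bigr|^2+\E_v\bigl|(P_\tau a)(X_t)-(P_{\tau+t}a)(v)\bigr|^2 .
\end{equation}
By (\ref{eq-expansion}), the first term on the right equals
\[
\sum_{i\ge2}\frac{(1-e^{-(\tau+t)\gamma_i})^2}{\gamma_i}\,\varphi_i(v)^2\le\int_0^{\tau+t}p_s(v,v)\,ds\le r_v(x).
\]
The integral of the second term against $\nu$ equals
\[
\sum_{i\ge2}\frac{e^{-2\tau\gamma_i}(1-e^{-2t\gamma_i})}{\gamma_i}\le\frac t\tau\sum_{i\ge2}\frac1{\gamma_i}\le\frac2{\beta_m^2}.
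\]
On the event $\{x_m(v^*)=x\}$, estimate $a_{v^*}$ by $(P_\tau a)(X_t)$. This estimator is a function of $T_m$. Summing over the at most $1+3\beta_m$ values of $x$, we obtain
\[
D_m\le\E\,r_{v^*}\bigl(x_m(v^*)\bigr)+8/\beta_m .
\]
Together with (\ref{eq-rate}), this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-upper}]
Let $T_0$ be constant, define $D_0\le1$ accordingly, and put $e_m=\E|\E(Z\mid T_m)|^2$. Then $e_0=0$ and $e_m\le n$. Lemma \ref{lem-code} shows that $D_m\to0$. Hence $M=\E\langle a_{v^*},Z\rangle$ is the sum of the expected inner products of the increments of the martingales $\E(a_{v^*}\mid T_m)$ and $\E(Z\mid T_m)$. These increments have second moments $D_{m-1}-D_m$ and $e_m-e_{m-1}$. Therefore
\[
M\le\sum_{m\ge1}\Bigl(\frac{\lambda_m}2(D_{m-1}-D_m)+\frac{e_m-e_{m-1}}{2\lambda_m}\Bigr)
\le\frac{D_0}2+\sum_{m\ge1}w_m\Bigl(\beta_mD_m+\frac{e_m}2\Bigr),
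\]
where we summed by parts and used $w_m\beta_m=(\lambda_{m+1}-\lambda_m)/2$. The series $\sum w_m\,m\log(m+1)$ converges. So (\ref{eq-info}) and Lemma \ref{lem-code} give
\[
M\le C+\int\sum_{m\ge1}w_mK_v^\nu(\beta_m)\,\nu(dv).
\]

It remains to compare the sum with $J(K)$, for $K=K_v^\nu$. On $[\lambda_m,\lambda_{m+1}]$ the measure $\lambda^{-2}d\lambda$ has mass $w_m$, and the average of $\lambda^2/2$ under it is $\beta_m$. Hence the difference
\[
w_mK(\beta_m)-\int_{\lambda_m}^{\lambda_{m+1}}K(\lambda^2/2)\,\frac{d\lambda}{\lambda^2}
\]
does not change when a linear function is subtracted from $K$. Let $k_m\in[0,3]$ be the right derivative of $K$ at $\lambda_m^2/2$, and subtract $k_{m+1}\beta$. By concavity, the difference is at most
\[
w_m(k_m-k_{m+1})\,\frac{\lambda_{m+1}^2-\lambda_m^2}2\le C(k_m-k_{m+1}).
\]
These bounds telescope, so $\sum_mw_mK(\beta_m)\le J(K)+C$.
\end{proof}

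\section{Finding a high point layer by layer}\label{sec-lower}

In this section we prove the matching lower bound.

\begin{prop}\label{prop-lower}
For every probability measure $\nu$ with full support, $M\ge\Phi(\nu)-C$.
\end{prop}

Let $\xi_1,\xi_2,\dots$ be independent centered Gaussian fields on $V$ with covariances
\[
Q_x(u,v)=\int_{e^{-x}}^{e^{1-x}}p_t(u,v)\,dt .
\]
Write $s_x(v)=Q_x(v,v)=r_v(x-1)-r_v(x)$. The second moment argument uses the geometry of the graph only through
\begin{equation}\label{eq-rowsum}
Q_x\ge0\qquad\text{and}\qquad\int Q_x(u,v)\,\nu(du)\le e^{1-x}.
\end{equation}

\subsection{Choosing the tilts}

We shall look for a vertex $v$ at which $\xi_x(v)$ is close to $\lambda_x(v)s_x(v)$ for all $x$. The cost of this in the first $y$ layers has to stay a little below $y$. Let $B=12A+11$, with $A$ as in (\ref{eq-smallball}). Let $x_0$ be the least power of two with $Bx_0^{-2/3}\le1/2$.

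\begin{lemma}\label{lem-tilt}
For each $v$ there is a nondecreasing sequence $\lambda_x=\lambda_x(v)\in[0,x^2]$, vanishing for $x<x_0$, such that, with $s_x=s_x(v)$:
\begin{enumerate}
\item[(i)] $\frac12\sum_{x\le y}\lambda_x^2s_x\le y-By^{1/3}$ for all $y\ge x_0$;
\item[(ii)] $\sum_{x\ge x_0}\lambda_x^{-2}\le C$;
\item[(iii)] $\sum_x\lambda_xs_x\ge J(K_v^\nu)-C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hat r$ be the greatest convex minorant of $r_v$ on the nonnegative integers, and put $\hat s_x=\hat r(x-1)-\hat r(x)$. Since $e^{-x}\le\hat r(x)\to0$, the sequence $\hat s_x$ is positive and nonincreasing, with sum at most $3$. Replacing $r_v$ by $\hat r$ does not change the minimum in (\ref{eq-K}). Hence
\[
K_v^\nu(\beta)=\sum_{x\ge1}\min(1,\beta\hat s_x),\qquad J(K_v^\nu)=\sum_{x\ge1}\sqrt{2\hat s_x}.
\]
Set $\ell_x=\sqrt{2/\hat s_x}$. The set where $\hat r=r_v$ contains $0$, and it is unbounded because $\hat r$ is not eventually affine. Between two consecutive points of this set, $\ell_x$ is constant. On such an interval the partial sums of $s_x$ are at most those of $\hat s_x$, and the two totals agree. It follows that
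\begin{equation}\label{eq-hull}
\frac12\sum_{x\le y}\ell_x^2s_x\le y\quad\text{for all }y,\qquad\sum_x\ell_xs_x=J(K_v^\nu).
\end{equation}

For $x\ge x_0$, define $\lambda_x=(1-Bx^{-2/3})\min(\ell_x,x^2)$. Then (i) follows from (\ref{eq-hull}), and (ii) follows from $\sum\ell_x^{-2}\le3/2$. Note that $4Bx^{-2/3}\ge1$ for $x<x_0$. So for all $x\ge1$,
\[
\ell_x-\lambda_x\le4Bx^{-2/3}\ell_x+x^{-2}\ell_x^2\le4B+(4B+1)\,x^{-4/3}\ell_x^2 .
\]
Summation by parts in (\ref{eq-hull}) gives $\sum x^{-4/3}\ell_x^2s_x\le2\sum x^{-4/3}$. Since $\sum s_x\le3$, this proves (iii).
\end{proof}

\subsection{A second moment estimate}

Fix a power of two $N>x_0$. In this subsection $x$ and $y$ range over $[x_0,N)$ unless stated otherwise. Split this range into the blocks $I_j=[2^j,2^{j+1})$, and put $\omega_j=2^{j/3}$. Let
\[
Y_x(v)=\lambda_x(v)\xi_x(v),\qquad\sigma_x(v)=\var Y_x(v)=\lambda_x(v)^2s_x(v).
\]
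For $z\in\mathbb R^{I_j}$, define
\[
F_j(z)=\min\Bigl\{1,\ \Bigl(\omega_j+1-\max_{y\in I_j}\Bigl|\sum_{x\in I_j,\,x\le y}z_x\Bigr|\Bigr)_+\Bigr\}.
\]
This is a cutoff for a tube of width $\omega_j$, and it is $1$-Lipschitz in each coordinate. Arguments of $F_j$ are always restricted to $I_j$. By Lemma \ref{lem-tilt}(i), $\sum_{x\in I_j}\sigma_x(v)\le4\omega_j^3$. Embedding the partial sums in a Brownian motion and applying (\ref{eq-smallball}), we get
\begin{equation}\label{eq-q}
q_j(v):=\E F_j\bigl(Y(v)\bigr)\ge e^{-A\omega_j}.
\end{equation}
Define
\[
W_{v,j}=\frac{F_j\bigl(Y(v)-\sigma(v)\bigr)}{q_j(v)}\exp\sum_{x\in I_j}\Bigl(Y_x(v)-\frac{\sigma_x(v)}2\Bigr),\qquad
W_v=\prod_jW_{v,j},\qquad W=\int W_v\,\nu(dv).
\]
The exponential factor shifts the mean of $Y(v)$ to $\sigma(v)$, so $\E W_{v,j}=1$. Different blocks are independent, so $\E W_v=\E W=1$. Since $\sum_{j:\,2^j\le y}\omega_j\le5y^{1/3}$, the partial sums $S_y(v)=\sum_{x\le y}(Y_x(v)-\sigma_x(v))$ satisfy
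\begin{equation}\label{eq-tube}
|S_y(v)|\le10y^{1/3}\qquad\text{whenever }\prod_{j:\,2^j\le y}W_{v,j}>0.
\end{equation}

\begin{lemma}\label{lem-second}
$\E W^2\le C$.
\end{lemma}

\begin{proof}
Fix $u$ and $v$. Call $x$ \emph{bad} for this pair if $Q_x(u,v)>x^{-6}e^{-2Ax^{1/3}}$. Let $\rho_x\ge0$ be the covariance of $Y_x(u)$ and $Y_x(v)$. If $x$ is not bad, then $\rho_x\le x^{-2}e^{-2Ax^{1/3}}$.

Suppose first that $I_j$ contains no bad index. By (\ref{eq-q}), the sum $\bar\rho=\sum_{x\in I_j}\rho_x$ is at most $2^{-j}q_j(u)q_j(v)$. Shifting the means gives
\[
q_j(u)q_j(v)\,\E W_{u,j}W_{v,j}=e^{\bar\rho}\;\E\bigl[F_j(Y(u)+\rho)\,F_j(Y(v)+\rho)\bigr].
\]
Removing the two shifts by $\rho$ changes the last expectation by at most $2\bar\rho$. Next, multiply the covariances between $Y(u)$ and $Y(v)$ by $\theta\in[0,1]$. By Gaussian interpolation, applied to a mollification of $F_j$, the derivative of the expectation in $\theta$ is
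\[
\sum_{x\in I_j}\rho_x\,\E\bigl[\partial_xF_j(Y(u))\,\partial_xF_j(Y(v))\bigr]\le\bar\rho .
\]
At $\theta=0$ the expectation is $q_j(u)q_j(v)$. Altogether,
\[
\E W_{u,j}W_{v,j}\le e^{\bar\rho}\,(1+3\cdot2^{-j})\le\exp(4\cdot2^{-j}).
\]
So the blocks without a bad index contribute a bounded factor to $\E W_uW_v$. In particular, $\E W_uW_v\le C$ if no index is bad.

Otherwise let $y$ be the largest bad index, say $y\in I_j$. By (\ref{eq-q}), (\ref{eq-tube}) and Lemma \ref{lem-tilt}(i),
\begin{align*}
\prod_{i\le j}W_{u,i}&\le e^{5Ay^{1/3}}\exp\sum_{x<2^{j+1}}\Bigl(Y_x(u)-\frac{\sigma_x(u)}2\Bigr),\\
\prod_{i\le j}W_{v,i}&\le e^{5Ay^{1/3}}\,e^{y+(10-B)y^{1/3}}\exp\sum_{y<x<2^{j+1}}\Bigl(Y_x(v)-\frac{\sigma_x(v)}2\Bigr).
\end{align*}
The product of the two random exponentials has expectation $\exp\sum_{y<x<2^{j+1}}\rho_x\le e$. Including the later blocks, we find
\[
\E W_uW_v\le C\exp\bigl(y+(10A+10-B)y^{1/3}\bigr).
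\]
For fixed $v$, Markov's inequality and (\ref{eq-rowsum}) show that the vertices $u$ for which $y$ is bad have $\nu$-measure at most $y^6\exp(1-y+2Ay^{1/3})$. Since $B=12A+11$, we conclude that
\[
\E W^2\le C+C\sum_{y\ge1}y^6e^{-y^{1/3}}\le C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-lower}]
Let $\xi=\sum_{1\le x<N}\xi_x$. On the event $\{W_v>0\}$ we have, dropping $v$ from the notation,
\[
\sum_{x_0\le x<N}(\xi_x-\lambda_xs_x)=\sum_{x_0\le x<N}\frac{S_x-S_{x-1}}{\lambda_x}
\ge-\frac{10x_0^{1/3}}{\lambda_{x_0}}-10\sum_{x_0<x<N}\frac{x^{-2/3}}{\lambda_x}\ge-C.
\]
The first inequality is summation by parts, using (\ref{eq-tube}) and the monotonicity of $\lambda_x$. The second is the Cauchy--Schwarz inequality with Lemma \ref{lem-tilt}(ii). The layers with $x<x_0$ are centered and independent of $W_v$. Therefore
\[
\int\sum_{x<N}\lambda_x(v)s_x(v)\,\nu(dv)-C\le\int\E\bigl[W_v\,\xi(v)\bigr]\nu(dv)\le\E\bigl[W\max_v\xi(v)\bigr].
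\]
Since $\E W=1$, the right side is at most
\[
\E\max_v\xi(v)+\Bigl(\E W^2\cdot\var\max_v\xi(v)\Bigr)^{1/2}.
\]
The variance is at most $3$ by (\ref{eq-basic}), so Lemma \ref{lem-second} bounds the second term by $C$. By (\ref{eq-expansion}),
\[
\E\bigl(\xi(u)-\xi(v)\bigr)^2\le\int_0^\infty\bigl(p_t(u,u)+p_t(v,v)-2p_t(u,v)\bigr)\,dt=|a_u-a_v|^2 .
\]
So the Sudakov--Fernique inequality bounds the first term by $M$. Let $N\to\infty$ and apply Lemma \ref{lem-tilt}(iii).
\end{proof}

\section{From heat kernels to hitting times}\label{sec-compare}

We now know that $M=\sup_\nu\Phi(\nu)+O(1)$. In this section we remove the heat kernel from this formula.

\subsection{Comparing the two functionals}

\begin{prop}\label{prop-compare}
Let $\nu$ have full support, and let $\mu$ be any probability measure on $V$. For all $\beta>0$,
\begin{align}
\int\psi_v^\nu(\beta)\,\nu(dv)&\le\int K_v^\nu(\beta)\,\nu(dv)+C\log(2+\beta),\label{eq-compare1}\\
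\int K_v^\nu(\beta)\,\nu(dv)&\le\int\psi_v^\mu(\beta)\,\nu(dv)+C\log(2+\beta).\label{eq-compare2}
\end{align}
\end{prop}

The second inequality rests on a standard consequence of the maximum principle. Vertices that are all correlated with one vertex are, on average, just as correlated with each other.

\begin{lemma}\label{lem-maximum}
If $\alpha$ is a probability measure on $U\subseteq V$, then $|a_\alpha|^2\ge\min_{v\in U}g(u,v)$ for every $u\in V$.
\end{lemma}

\begin{proof}
We may assume that $\alpha$ minimizes $|a_\alpha|^2$ among probability measures on $U$. Let $h=\int g(\cdot,v)\,\alpha(dv)$. By optimality, $h=|a_\alpha|^2$ on the support of $\alpha$. For $w$ outside the support, (\ref{eq-green}) gives $\cE(h,\mathbf 1_w)=-\pi(w)<0$, so $h$ is larger at some neighbor of $w$. Hence $|a_\alpha|^2=\max h\ge h(u)\ge\min_{v\in U}g(u,v)$.
\end{proof}

\begin{lemma}\label{lem-tail}
For $u\in V$, an integer $x\ge0$ and $0<\delta\le1/2$,
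\[
\nu\bigl\{v:r_v(x)>H(u,v)+8\delta\bigr\}\le C\delta^{-4}e^{-x}.
\]
\end{lemma}

\begin{proof}
Partition this set into at most $C\delta^{-2}$ classes, on each of which $g(v,v)$ and $g(u,v)$ vary by at most $\delta$. It suffices to show that every class $U$ has $\nu(U)\le\delta^{-2}e^{-x}$. Suppose not. Let $\alpha=\nu(\cdot\mid U)$ and $h=\min_{v\in U}H(u,v)\le1$. By Lemma \ref{lem-maximum} and (\ref{eq-green}),
\begin{equation}\label{eq-spread}
\int|a_v-a_\alpha|^2\,\alpha(dv)=\int g(v,v)\,\alpha(dv)-|a_\alpha|^2\le\max_{v\in U}g(v,v)-\min_{v\in U}g(u,v)\le h+2\delta .
\end{equation}
Put $k=\delta e^x$. Expanding in the eigenfunctions $\varphi_i$, we have
\[
e^{-\delta}r_v(x)\le\int_0^\infty e^{-kt}p_t(v,v)\,dt=\sup_f\Bigl(2f(v)-|f|^2-k\int f^2d\nu\Bigr).
\]
Let $\bar f=\int f\,d\alpha$. Then $f(v)=\langle a_v-a_\alpha,f\rangle+\bar f$ and $\int f^2d\nu\ge\nu(U)\bar f^{\,2}$. So the supremum is at most
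\[
|a_v-a_\alpha|^2+\frac1{k\nu(U)}\le|a_v-a_\alpha|^2+\delta .
\]
With (\ref{eq-spread}), this gives $\int r_v(x)\,\alpha(dv)\le e^\delta(h+3\delta)\le h+8\delta$. But $r_v(x)>h+8\delta$ on $U$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-compare}]
Write $b=2+\beta$. We begin with (\ref{eq-compare2}). Fix $u$, and let $x(v)$ be the least $x\ge0$ with $r_v(x)\le H(u,v)+8/b$. Testing (\ref{eq-K}) at $x(v)$ and at $0$ gives
\[
K_v^\nu(\beta)-\beta H(u,v)\le8+\min\bigl(x(v),3\beta\bigr).
\]
By Lemma \ref{lem-tail}, $\nu\{v:x(v)>x\}\le Cb^4e^{-x}$. Hence
\[
\int\exp\bigl(K_v^\nu(\beta)-\beta H(u,v)\bigr)\,\nu(dv)\le Cb^5 .
\]
Averaging over $u$ with respect to $\mu$ yields $\int\exp(K_v^\nu(\beta)-\psi_v^\mu(\beta))\,\nu(dv)\le Cb^5$. Now (\ref{eq-compare2}) follows from Jensen's inequality.

For (\ref{eq-compare1}), let $t_x=b^{-2}e^{-x}$, and apply Jensen's inequality under the law of $X_{t_x}$ started from $v$:
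\[
\psi_v^\nu(\beta)\le\E_v\bigl[\log p_{t_x}(v,X_{t_x})+\beta H(X_{t_x},v)\bigr]\le x+\log(3b^2)+\beta\,\E_vH(X_{t_x},v).
\]
Let $\phi(u)=\langle a_u,a_\nu\rangle$. By (\ref{eq-green}), $|\phi|=|a_\nu|\le1$ and $H(u,v)=\langle a_v-a_u,a_v-a_\nu\rangle+\phi(v)-\phi(u)$. So (\ref{eq-expansion}) gives
\[
\E_vH(X_t,v)=\int_0^t\bigl(p_s(v,v)-1\bigr)\,ds+(\phi-P_t\phi)(v).
\]
Choosing the best $x$ for each $v$, we obtain
\[
\psi_v^\nu(\beta)\le K_v^\nu(\beta)+\log(3b^2)+\beta\sum_{x\ge0}\bigl|(\phi-P_{t_x}\phi)(v)\bigr|.
\]
Since $(1-e^{-z})^2\le z$, we have $\|\phi-P_t\phi\|_{L^2(\nu)}^2\le t|\phi|^2\le t$. Thus the last term has integral at most $\beta\sum_x\sqrt{t_x}\le3$.
\end{proof}

\subsection{Proofs of the main theorems}

All functions $\psi$ to which we apply $J$ satisfy $0\le\psi(\beta)\le3\beta$. So the range $\lambda\le1$ contributes at most $3/2$ to $J(\psi)$. On the range $\lambda\ge1$, an error of $C\log(2+\beta)$ in $\psi$ changes $J(\psi)$ by at most a constant.

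\begin{proof}[Proof of Theorem \ref{thm-gff}]
We prove (\ref{eq-goal}). Let $\nu$ be the law of $v^*$. For every $\mu$, Proposition \ref{prop-upper} and (\ref{eq-compare2}) give
\[
M\le\Phi(\nu)+C\le\int J(\psi_v^\mu)\,\nu(dv)+C\le\max_vJ(\psi_v^\mu)+C.
\]
For the other direction, let $0<\epsilon<1/n$, and let $\Delta$ be the set of probability measures that give mass at least $\epsilon$ to each vertex. The function $L(\mu,\nu)=\int J(\psi_v^\mu)\,\nu(dv)$ is continuous on $\Delta\times\Delta$, convex in $\mu$ and linear in $\nu$. By the minimax theorem,
\[
(1-n\epsilon)\inf_\mu\max_vJ(\psi_v^\mu)\le\min_{\mu\in\Delta}\max_{\nu\in\Delta}L(\mu,\nu)=\max_{\nu\in\Delta}\min_{\mu\in\Delta}L(\mu,\nu)\le\max_{\nu\in\Delta}L(\nu,\nu).
\]
By (\ref{eq-compare1}) and Proposition \ref{prop-lower}, $L(\nu,\nu)\le\Phi(\nu)+C\le M+C$. Let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-spectral}]
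By symmetry, the law of $v^*$ is the uniform measure $\pi$. So Propositions \ref{prop-upper} and \ref{prop-lower} give $|M-\Phi(\pi)|\le C$. The $\pi$-walk is the original walk, sped up as in Section \ref{sec-prelim}, and we rescale $\gamma_i$ and $\Theta$ accordingly. The functions $r=r_v$ and $K=K_v^\pi$ do not depend on $v$, and
\[
r(x)=e^{-x}+\sum_{i\ge2}\frac{1-\exp(-\gamma_ie^{-x})}{\gamma_i}.
\]
We compare $K$ with
\[
\widetilde K(\beta)=\min_{1\le j\le n}\Bigl(\log j+\beta\sum_{i>j}\frac1{\gamma_i}\Bigr)=\int_0^{\log n}\min\bigl(1,\beta\,\Theta'(x)\bigr)\,dx .
\]
Let $b=2+\beta$. Given $j$, take $x=\lceil\log(jb)\rceil$. Then $r(x)\le je^{-x}+\sum_{i>j}1/\gamma_i$, and therefore $K(\beta)\le\widetilde K(\beta)+\log b+2$.

Conversely, given $x$, take $j=\min(n,\lceil be^x\rceil)$. By (\ref{eq-basic}), $\gamma_i\ge i-1\ge be^x$ for $i>j$. Hence $r(x)\ge\sum_{i>j}1/\gamma_i-e^{-b}$, and therefore $\widetilde K(\beta)\le K(\beta)+\log(2b)+1$.

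It follows that $|M-J(\widetilde K)|\le C$, where $J(\widetilde K)=\int_0^{\log n}\sqrt{2\Theta'(x)}\,dx$. Undoing the normalization gives the statement for the GFF, and (\ref{eq-cov-gff}) gives the statement for the cover time.
\end{proof}

\section{Discussion and further questions}\label{sec-discussion}

\emph{Other Gaussian processes.} Formula (\ref{eq-goal}) makes sense for any covariance $g$, with $H$ defined by (\ref{eq-green}), but it is false in that generality. Take the process $\sum_{i\le d}\sigma_iZ_i$ indexed by $\sigma\in\{-1,1\}^d$, with independent standard Gaussians $Z_i$. Its expected maximum is $d\sqrt{2/\pi}\approx0.80\,d$. The formula gives $2d\int_0^\infty(1+e^{\lambda^2})^{-1}d\lambda\approx1.07\,d$, while the permitted error is $O(\sqrt d)$. So the Markov structure of the free field is essential.

\medskip
\emph{Computing beyond the error term.} Feige and Zeitouni \cite{FZ09}, following Aldous and Fill, ask for a deterministic algorithm that approximates the cover time in time polynomial in $n$ and $1/\epsilon$, and they give one for trees. Exact computation is \#P-hard \cite{Aghazadeh}. We do not settle their question, but a separate short argument comes within a quasi-polynomial factor.

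\begin{prop}\label{prop-quasi}
There is a deterministic algorithm that, given a connected simple graph on $n$ vertices, a vertex $v$ and $\epsilon\in(0,1)$, computes $\E_v\taucov$ within additive error $\epsilon$ in time $\exp(\log^{O(1)}(n/\epsilon))$.
\end{prop}

\begin{proof}
We use Nisan's generator \cite{Nisan}. For large $S$, it lists in time $\exp(\log^{O(1)}S)$ a multiset of strings in $\{0,1\}^S$ with the following property. Every Boolean circuit of depth three and size at most $S$ accepts a fraction of the list that is within $1/S$ of its acceptance probability on uniform inputs.

Work in discrete time. Since $\tcov\le n^3$ \cite{AKLLR}, there is a power of two $T=O(n^3\log(2n/\epsilon))$ such that $\E_v\taucov$ is within $\epsilon/3$ of $\sum_{t<T}\P_v(\taucov>t)$. Generate the walk by bisection. First sample $X_T$. Then, for each dyadic time interval, sample the position at its midpoint given the positions at its ends. These conditional laws are computed from powers of $P$. Make each choice by inverting a distribution function, using a separate block of $b=O(\log(n/\epsilon))$ random bits. The total variation error is at most $Tn2^{-b}$, which we make smaller than $\epsilon/(3T)$.

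Each position $X_s$ now depends on a fixed set of at most $b(1+\log_2T)$ bits. So $\{X_s=u\}$ is a disjunction of $\exp O(\log^2(n/\epsilon))$ conjunctions of literals. Consequently
\[
\{\taucov\le t\}=\bigcap_{u\in V}\,\bigcup_{s\le t}\{X_s=u\}
\]
is computed by a circuit of depth three and size $S=\exp O(\log^2(n/\epsilon))$. We may assume $S\ge3T/\epsilon$. Generate one walk from each string in Nisan's list, and output the average of $\min(\taucov,T)$.
\end{proof}

\emph{Fluctuations on transitive graphs.} Theorem \ref{thm-spectral} locates $\sqrt{\taucov}$ within a window of order $\sqrt{\thit}$, but the true fluctuations can be smaller. The analogy with random energy models suggests that they are governed by the largest slope of $\Theta$,
\[
\Theta'(0+)=\max_{2\le j\le n}\frac1{\log j}\sum_{i=2}^j\frac1{\gamma_i}.
\]
This has order $n/\log n$ on the complete graph and order $n$ on the planar torus, in agreement with the known fluctuation scales there.

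\begin{question}
Is $\var\sqrt{\taucov}$ comparable to $\Theta'(0+)$, up to universal constants, on every vertex-transitive graph?
\end{question}

\end{document}
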